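# Dependence of harmonic measure on the domain: the Coifman–Meyer theorem in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The boundary correspondence of a Riemann mapping is the distribution function of harmonic measure. Coifman and Meyer proved that the logarithm of its derivative depends real-analytically, in BMO, on a chord-arc curve. We prove a theorem of this kind in every dimension: at each chord-arc domain in $\mathbb R^{n+1}$ with unbounded boundary, the logarithm of the Poisson kernel is a real-analytic BMO-valued function of Lipschitz deformations of the boundary. No flatness or graph structure is assumed. We also show that the logarithm of elliptic measure is real-analytic on the whole cone of symmetric Dahlberg–Kenig–Pipher coefficients, and on the whole set of symmetric Fefferman–Kenig–Pipher perturbations of a given operator. For merely bounded coefficients it is real-analytic with values in a Bloch space.

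## 1 Background

Shen and Wu [SW] asked how a Riemann mapping varies with its Jordan curve, and answered the question for Weil–Petersson curves. This paper treats the form of the question that makes sense in every dimension.

We start in the plane. Let $f$ map the upper half plane conformally onto a domain bounded by a Jordan curve $\Gamma$ through $\infty$, with $f(\infty)=\infty$. Then $u=\operatorname{Im}f^{-1}$ is a positive harmonic function vanishing on $\Gamma$. If $u$ is extended by zero, its Laplacian is the image of Lebesgue measure under $f$, that is, harmonic measure with pole at infinity.

Suppose $\Gamma$ is a chord-arc curve with arc-length parametrization $z$, write $z'=e^{ib}$, and define $h_1$ by $f\circ h_1=z$. Then $h_1'$ is the Poisson kernel. Coifman and Meyer [CM] proved that $b\mapsto\log h_1'$ is real-analytic in the BMO norm. Semmes [Se1] gave a quasiconformal proof, Wu [Wu] treated bounded curves, and [SW] contains the version in $H^{1/2}$. The Poisson kernel is the right object here: Wei and Matsuzaki [WM] showed that $\log f'$ is not even continuous in $b$ on the space of chord-arc curves.

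In higher dimensions there is no Riemann mapping, but the Poisson kernel $k$ remains. Dahlberg [Da] proved that $\log k\in\mathrm{BMO}$ on Lipschitz domains. David–Jerison [DJ] and Semmes [Se2] extended this to chord-arc domains, and Kenig–Toro [KT1] showed that the norm is small when the boundary is nearly flat. For operators with variable coefficients there are parallel results of Fefferman–Kenig–Pipher [FKP], Kenig–Pipher [KP] and Hofmann–Martell–Mayboroda–Toro–Zhao [HMMTZ]; see also [AHMT], and [Es], [BTZ] for small norms. These theorems estimate the size of $\log k$. Regular dependence on the coefficients is known for $L^2$ solution operators on a half-space, and hence above Lipschitz graphs (see [FJK], [AAAHK], [AA]). To our knowledge, no analogue of the Coifman–Meyer theorem has been available for chord-arc domains in dimension three or higher.

To prove analyticity one must let the deformation become complex. The maximum principle and Harnack's inequality are then lost, and one has to show that a complex Poisson kernel exists, does not vanish, and has a logarithm in BMO. We do this without conformal mappings or layer potentials. The statements are in section 2.

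We write $a\lesssim b$ if $a\le Cb$ with a constant depending only on the dimension and on the structural constants of the domain and the operator, and $a\asymp b$ if $a\lesssim b\lesssim a$. The dot product on $\mathbb C^{n+1}$ is bilinear.

## 2 Introduction and statement of results

### 2.1 Domains and elliptic measures

Let $\Omega\subset\mathbb R^{n+1}$, $n\ge1$, be a domain. Put $\delta(X)=\operatorname{dist}(X,\partial\Omega)$ and $\Delta(x,r)=B(x,r)\cap\partial\Omega$, and let $\sigma$ be $n$-dimensional Hausdorff measure on $\partial\Omega$. We call $\Omega$ an *NTA domain* (see [JK]) if the following hold for some $M$.

- Each ball $B(x,r)$ with $x\in\partial\Omega$, $0<r<\infty$, contains a ball of radius $r/M$ in $\Omega$, and another in the complement.
- Points $X,Y\in\Omega$ with $|X-Y|\le2^m\min\{\delta(X),\delta(Y)\}$, $m\ge1$, are joined by a chain of at most $Mm$ balls in $\Omega$ whose diameters are within a factor $M$ of their distances to $\partial\Omega$.

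The boundary is then unbounded. If also $\sigma(\Delta(x,r))\asymp r^n$, then $\Omega$ is a *chord-arc domain*.

Let $\mathcal M$ be the open cone of bounded, real symmetric, uniformly elliptic matrix functions on $\Omega$. For $A\in\mathcal M$ there is a positive solution $u_A$ of $\operatorname{div}A\nabla u_A=0$ vanishing continuously on $\partial\Omega$. It is unique up to a constant factor. The *elliptic measure with pole at infinity* is the doubling measure $\omega_A$ on $\partial\Omega$ with
$$\int\phi\,d\omega_A=-\int_\Omega A\nabla u_A\cdot\nabla\phi\,dX\tag{2.1}$$
for all compactly supported Lipschitz functions $\phi$ (see [Ke], [KT2]). For $A=\mathrm{Id}$ it is harmonic measure. All function spaces for logarithms are taken modulo constants, so the free factor plays no role.

Doubling measures $\mu,\nu$ on $\partial\Omega$ are *$A_\infty$-equivalent* if there are $C,a>0$ with $\nu(F)/\nu(\Delta)\le C(\mu(F)/\mu(\Delta))^a$ for all Borel subsets $F$ of surface balls $\Delta$. We use the standard facts about this relation (see [ST]). It is an equivalence relation. It holds exactly when $\nu=e^w\mu$ with $\nu(\Delta)\le C\mu(\Delta)\exp w_\Delta$, where $w_\Delta$ is the $\mu$-average. In that case $w\in\mathrm{BMO}(\mu)=\mathrm{BMO}(\nu)$, with equivalent norms. On a chord-arc domain, harmonic measure is $A_\infty$-equivalent to $\sigma$ by [DJ].

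### 2.2 Spaces of perturbations

Let $\operatorname{Lip}(\partial\Omega)$ be the space of Lipschitz maps $v:\partial\Omega\to\mathbb C^{n+1}$ modulo constants, normed by the Lipschitz constant $\|v\|$. Suppose $\Omega$ is chord-arc and $v$ is real with $\|v\|<1$. Extend $v$ to a contraction $V$ of $\mathbb R^{n+1}$. Then $\Phi=\mathrm{id}+V$ is bi-Lipschitz and $\Omega_v=\Phi(\Omega)$ is a chord-arc domain. It does not depend on $V$, because the segment between two extensions gives an isotopy which keeps the boundary in place. Let $k_v$ be the density, with respect to $\sigma$, of the harmonic measure of $\Omega_v$ pulled back by $\Phi$. In the plane this is the function $h_1'$ of section 1 for the deformed parametrization.

Let $\mathcal W$ be the family of maximal closed dyadic cubes $J\subset\Omega$ with $\operatorname{dist}(J,\partial\Omega)\ge10\operatorname{diam}J$. Denote by $\ell(J)$ the side length, by $X_J$ the center, and by $x_J$ a boundary point nearest to $X_J$. Write $J\sim J'$ if the cubes meet, and let $\hat J$ be the union of all $J'\sim J$. For a doubling measure $\mu$ put $\mu_J=\mu(\Delta(x_J,\ell(J)))$. The Carleson norm of a function $g$ on $\mathcal W$ is given by
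$$\|g\|_{\mathcal C(\mu)}^2=\sup_{x\in\partial\Omega,\ t>0}\frac1{\mu(\Delta(x,t))}\sum_{J\in\mathcal W(x,t)}|g(J)|^2\mu_J,$$
where $\mathcal W(x,t)=\{J:\ell(J)\le t,\ |x_J-x|\le t\}$. It dominates a multiple of $\sup|g|$.

For a complex matrix function $E$, let $E^*(J)$ be the essential supremum of $|E|$ on $J$, and $\operatorname{osc}E(J)$ its essential oscillation on $\hat J$. Define Banach spaces $\mathcal O$ and $\mathcal F(\mu)$ by
$$\|E\|_{\mathcal O}=\|E\|_\infty+\|\operatorname{osc}E\|_{\mathcal C(\sigma)},\qquad\|E\|_{\mathcal F(\mu)}=\|E^*\|_{\mathcal C(\mu)}.$$
These express the Dahlberg–Kenig–Pipher condition and the Fefferman–Kenig–Pipher condition, respectively.

Finally, put $\phi_{x,r}(Y)=\min\{1,(2-|Y-x|/r)_+\}$ and $\mu[x,r]=\int\phi_{x,r}\,d\mu$. The *Bloch space* $\mathcal B$ consists of the functions $F$ on $\partial\Omega\times(0,\infty)$, modulo constants, with finite norm
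$$\|F\|_{\mathcal B}=\sup\{|F(x,r)-F(x',r')|:\ |x-x'|\le r,\ r/2\le r'\le r\}.$$

### 2.3 Statement of main results

**Theorem 2.1.** *Let $\Omega\subset\mathbb R^{n+1}$ be a chord-arc domain. There are $\varepsilon,C>0$, depending only on $n$ and the chord-arc constants, such that $v\mapsto\log k_v$ extends to a holomorphic map from the ball $\|v\|<\varepsilon$ of $\operatorname{Lip}(\partial\Omega)$ into $\mathrm{BMO}(\sigma)$. On this ball*
$$\log k_v=\log k_0+\sum_{m\ge1}\Lambda_m(v),\qquad\|\Lambda_m(v)\|_{\mathrm{BMO}(\sigma)}\le C^m\|v\|^m,$$
*where $\Lambda_m$ is a homogeneous polynomial of degree $m$.*

Every chord-arc domain can serve as the base point, so this is a global statement. Here are two instances. The second concerns the higher-dimensional counterpart of conformal sewing.

**Corollary 2.1.** *For a real Lipschitz function $\varphi$ on $\mathbb R^n$, let $k_\varphi\,dx$ be the projection to $\mathbb R^n$ of the harmonic measure of the domain above its graph. Then $\varphi\mapsto\log k_\varphi\in\mathrm{BMO}(\mathbb R^n)$ is real-analytic on the whole space of Lipschitz functions.*

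**Corollary 2.2.** *If two disjoint chord-arc domains $\Omega^\pm$ have the same boundary, then $v\mapsto\log(k_v^+/k_v^-)$ is real-analytic near $0$, with values in $\mathrm{BMO}(\sigma)$.*

Theorem 2.1 comes from the first of three theorems on variable coefficients.

**Theorem 2.2.** *Let $\Omega$ be a chord-arc domain. Then $A\mapsto\log(d\omega_A/d\sigma)$ is a real-analytic map from the whole cone $\mathcal M\cap\mathcal O$ into $\mathrm{BMO}(\sigma)$.*

In the next two theorems the boundary may be fractal.

**Theorem 2.3.** *Let $\Omega$ be an NTA domain, $A_*\in\mathcal M$ and $\omega_*=\omega_{A_*}$. Then $E\mapsto\log(d\omega_{A_*+E}/d\omega_*)$ is a real-analytic map from $\{E\in\mathcal F(\omega_*):A_*+E\in\mathcal M\}$ into $\mathrm{BMO}(\omega_*)$.*

Without a Carleson condition, elliptic measures may be mutually singular [CFK]. Analyticity nevertheless survives, in a form parallel to the holomorphic dependence of $\log f'$, as a Bloch function, on the Beltrami coefficient.

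**Theorem 2.4.** *Let $\Omega$ be an NTA domain. Then $A\mapsto\log\omega_A[x,r]$ is a real-analytic map from $\mathcal M$, with the $L^\infty$ norm, into $\mathcal B$.*

**Remark.** The absolute continuity implicit in Theorems 2.2 and 2.3 is known from the works cited in section 1. Our proof does not use it, and recovers it for symmetric matrices.

**Remark.** As in [SW], the boundary passes through infinity, and the pole is placed there. We do not treat bounded domains or the inverse problem. Theorem 2.1 uses the Lipschitz norm, whereas [CM] also allows rotations which are small only in BMO. Such deformations belong to Theorems 2.2 and 2.3. Indeed, a bi-Lipschitz map $\Phi$ pulls the Laplacian back to the matrix
$$A_\Phi=|\det D\Phi|\,(D\Phi^TD\Phi)^{-1},\tag{2.2}$$
which does not see the rotation in $D\Phi$. This is how BMO enters in the planar argument of Semmes [Se1].

## 3 Whitney cubes and Carleson measures revisited

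In sections 3–5, $\Omega$ is an NTA domain and $A_0\in\mathcal M$. We write $u=u_{A_0}$ and $\omega=\omega_{A_0}$, and $G$ is the Green function. We need the classical boundary estimates.

**Proposition 3.1** ([CFMS], [JK], [Ke], [KT2])**.** *There is $\kappa\in(0,1)$ with the following properties, where $x\in\partial\Omega$.*

1. *$u(X_J)\ell(J)^{n-1}\asymp\omega_J$, and $u(Y)\lesssim(\delta(Y)/r)^\kappa r^{1-n}\omega(\Delta(x,r))$ for $Y\in\Omega\cap B(x,r)$.*
2. *If $\operatorname{div}A_0\nabla W=0$ and $|W|\le u$ in $\Omega\cap B(x,r)$, then the oscillation of $W/u$ on $\Omega\cap B(x,s)$ is $\lesssim(s/r)^\kappa$ for $s\le r$.*
3. *If $r=|X-Y|\ge c\,\delta(Y)$ and $y$ is a boundary point nearest to $Y$, then*
$$G(X,Y)\le C(c)\Big(\frac{\delta(Y)}r\Big)^\kappa\frac{u(X)}{\omega(\Delta(y,r))}.$$

Part 3 combines the usual estimates. Boundary Hölder continuity moves $Y$ to distance $\asymp r$ from the boundary. The boundary Harnack principle does the same for $X$, keeping $G/u$ comparable. For the resulting separated pair $G\lesssim r^{1-n}$, and part 1 applies.

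We also use Christ's dyadic cubes [Ch] for the doubling measure $\omega$. For each $j\in\mathbb Z$ they form a family $\mathcal D_j$ of disjoint relatively open sets covering $\omega$-almost all of $\partial\Omega$, and the families are nested. A cube $Q\in\mathcal D_j$ has diameter $\lesssim\ell(Q)=2^{-j}$ and contains a surface ball of radius $\gtrsim\ell(Q)$. For some $\eta\in(0,1)$,
$$\omega\{x:\operatorname{dist}(x,Q)\le t\ell(Q),\ \operatorname{dist}(x,\partial\Omega\setminus Q)\le t\ell(Q)\}\lesssim t^\eta\omega(Q),\quad 0<t\le1.\tag{3.1}$$
Write $Q'\preceq Q$ if $Q'$ is $Q$ or one of its descendants. For $J\in\mathcal W$ choose a cube $Q_J$ with $\ell(Q_J)=\ell(J)$ and $x_J\in\overline{Q_J}$.

Let $\{\psi_J\}$ be a smooth partition of unity on $\Omega$, with $\psi_J\ge0$ supported in $\frac98J$ and $|\nabla\psi_J|\lesssim1/\ell(J)$. Put
$$\phi_Q=\sum_{Q_J\preceq Q}\psi_J,$$
and let $\mathcal S(Q)$ be the set of $J$ on which $\phi_Q$ is not constant. For such a $J$, either $\ell(J)\asymp\ell(Q)$, or $\ell(J)<\ell(Q)$ and $x_J$ is within $C\ell(J)$ of both $Q$ and $\partial\Omega\setminus Q$. The surface balls $\Delta(x_J,\ell(J))$ of a given size have bounded overlap. Hence (3.1) gives
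$$\sum_{J\in\mathcal S(Q),\ \ell(J)=t\ell(Q)}\omega_J\lesssim t^\eta\omega(Q),\tag{3.2}$$
and only values $t\lesssim1$ occur.

For $I,J\in\mathcal W$ and $a>0$ set
$$r(I,J)=\ell(I)+\ell(J)+|x_I-x_J|,\qquad\omega_{I,J}=\omega(\Delta(x_I,r(I,J))),$$
$$K_a(I,J)=\Big(\frac{\ell(I)\ell(J)}{r(I,J)^2}\Big)^a\frac{\omega_J}{\omega_{I,J}}.$$
These are almost diagonal matrices in the sense of Frazier–Jawerth [FJ]. The function $r$ satisfies the triangle inequality, and $\omega_{I,J}\asymp\omega_{J,I}$. Bounded overlap gives
$$\sum_{J\in\mathcal W(x,t)}\Big(\frac{\ell(J)}t\Big)^a\omega_J\le C(a)\,\omega(\Delta(x,t)),\qquad\sum_{t\le r(I,J)<2t}K_a(I,J)\le C(a)\Big(\frac{\ell(I)}t\Big)^a.\tag{3.3}$$
In particular $\sum_JK_a(I,J)\le C(a)$. From now on $\theta=\frac12\min\{\kappa,\eta\}$ and $K=K_\theta$.

**Lemma 3.1.**

1. *$\sum_PK(I,P)K_\kappa(P,J)\lesssim K(I,J)$.*
2. *If $|\lambda(J)-\lambda(J')|\le g(J)$ whenever $J\sim J'$, then*
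$$\sum_JK(I,J)|\lambda(J)-\lambda(I)|^2\lesssim\sum_JK(I,J)g(J)^2.$$
3. *If $h(I)^2=\sum_JK(I,J)g(J)^2$, then $\|h\|_{\mathcal C(\omega)}\lesssim\|g\|_{\mathcal C(\omega)}$.*

*Proof.* (1) Put $e(I,J)=\ell(I)\ell(J)/r(I,J)^2$ and $r=r(I,J)$. Since $r\,\ell(P)\le2r(I,P)r(P,J)$, we have $e(I,P)e(P,J)\le4e(I,J)$.

If $r(I,P)\ge r/2$, then $\omega_{I,P}\gtrsim\omega_{I,J}$, so the term is $\lesssim K(I,J)K_{\kappa-\theta}(J,P)$. This is summable in $P$.

If $r(I,P)<r/2$, then $r(P,J)\asymp r$ and $\omega_{P,J}\asymp\omega_{I,J}$. The term is then $\lesssim K(I,J)(\ell(P)/r)^{\kappa-\theta}\omega_P/\omega_{I,P}$. By (3.3), the cubes with $r(I,P)\asymp s$ contribute $\lesssim K(I,J)(s/r)^{\kappa-\theta}$. Sum over dyadic $s\le r$.

(2) Say that $P$ is *above* $I$ if $r(I,P)\le C\ell(P)$, where $C$ is a large constant. There are boundedly many such cubes of each size. Take interior corkscrew points near $x_I$ and near $x_J$ at the dyadic scales from $\ell(I)$ and $\ell(J)$, respectively, up to $r=r(I,J)$. Join successive ones, and the two top ones, by Harnack chains. We obtain a chain of neighboring cubes from $I$ to $J$, each of size $\lesssim r$ and above $I$ or $J$. By Cauchy–Schwarz,
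$$|\lambda(J)-\lambda(I)|^2\lesssim\sum_{\substack{P\text{ above }I\\ \ell(P)\lesssim r}}g(P)^2\Big(\frac r{\ell(P)}\Big)^{\theta/2}+\sum_{\substack{P\text{ above }J\\ \ell(P)\lesssim r}}g(P)^2\Big(\frac{\ell(P)}{\ell(J)}\Big)^{\theta/2}.$$
Multiply by $K(I,J)$ and sum over $J$. In the first sum, (3.3) bounds the coefficient of $g(P)^2$ by $C(\ell(I)/\ell(P))^\theta\asymp K(I,P)$. In the second sum $r(I,J)\asymp r(I,P)$, so
$$K(I,J)\asymp K(I,P)\,(\ell(J)/\ell(P))^\theta\,\omega_J/\omega_P,$$
and (3.3) again bounds the coefficient by $CK(I,P)$.

(3) Consider $\sum h(I)^2\omega_I$ over $I\in\mathcal W(x,t)$. Since $\omega_IK(I,J)\asymp\omega_JK(J,I)$, the cubes $J\in\mathcal W(x,2t)$ contribute $\lesssim\sum_{J\in\mathcal W(x,2t)}g(J)^2\omega_J$. The other cubes have $r(I,J)>t$. By (3.3) they contribute
$$\lesssim\sup g^2\sum_{I\in\mathcal W(x,t)}(\ell(I)/t)^\theta\omega_I\lesssim\sup g^2\cdot\omega(\Delta(x,t)).\qquad\square$$

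The next lemma is a standard stopping time argument.

**Lemma 3.2.** *Let $\mu$ be a doubling measure on $\partial\Omega$.*

1. *Suppose every cube $Q_0$ has disjoint proper descendants $Q_i$ with $\sum\mu(Q_i)\le\mu(Q_0)/2$ and $\sum g(J)^2\mu_J\le N\mu(Q_0)$, where the last sum is over those $J$ with $Q_J\preceq Q_0$ and $Q_J\not\preceq Q_i$ for all $i$. Then $\|g\|_{\mathcal C(\mu)}^2\le C(\mu)N$.*
2. *If $\mu'$ is $A_\infty$-equivalent to $\mu$, then the norms of $\mathcal C(\mu)$ and $\mathcal C(\mu')$ are equivalent.*

*Proof.* Repeat the decomposition inside each $Q_i$ and sum a geometric series. This gives $\sum_{Q_J\preceq Q_0}g(J)^2\mu_J\le2N\mu(Q_0)$, which proves (1).

For (2), let $\|g\|_{\mathcal C(\mu')}=1$. Stop at the maximal cubes $Q\preceq Q_0$ for which $\sum_{Q\preceq Q_J\preceq Q_0}g(J)^2>N$. By Chebyshev's inequality their total $\mu'$-measure is at most $C\mu'(Q_0)/N$. For large $N$ their total $\mu$-measure is therefore at most $\mu(Q_0)/2$. The unstopped cubes contribute at most $CN\mu(Q_0)$, so (1) applies. $\square$

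## 4 On solutions with complex coefficients, and proof of Theorem 2.4

For a function or vector field $f\in L^2_{loc}(\Omega)$ put
$$[f]_J=\frac{\ell(J)^n}{\omega_J}\Big(\frac1{|J|}\int_J|f|^2\Big)^{1/2},\qquad\|f\|_I^2=\sum_JK(I,J)[f]_J^2.$$
Let $\mathcal X$ be the space of complex vector fields with $\|f\|_I<\infty$. Let $\mathcal Y$ be the space of $W\in W^{1,2}_{loc}(\Omega)$ with
$$\|W\|_{I,1}=\|\nabla W\|_I+\|W/\delta\|_I<\infty.$$
Different cubes $I$ give equivalent norms, though not uniformly, so these Banach spaces do not depend on $I$. Compactly supported elements are dense in both. For $\mathcal Y$ one multiplies by finite sums of the $\psi_J$, whose gradients are $\lesssim1/\delta$.

By Proposition 3.1 and the inequalities of Harnack and Caccioppoli, $[\nabla u]_J\lesssim[u/\delta]_J\asymp1$. Thus $\|u\|_{I,1}\lesssim1$. Put $\lambda_I(W)=\int_IW\big/\int_Iu$. Below, $b$ denotes a complex number and $\Theta$ a constant complex antisymmetric matrix.

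**Lemma 4.1.** *For each $I$ there is a linear operator $T_I:\mathcal X\to\mathcal Y$, real on real fields, such that $\|T_If\|_{I,1}\lesssim\|f\|_I$ and*
$$\operatorname{div}(A_0\nabla T_If+f)=0,\qquad\lambda_I(T_If)=0,\qquad T_If-T_{I'}f\in\mathbb Cu,\tag{4.1}$$
$$T_I\big((bA_0+\Theta)\nabla u\big)=0.\tag{4.2}$$

*Proof.* Let $f$ have compact support in $\Omega$. Let $W$ be the finite energy solution of $\operatorname{div}(A_0\nabla W+f)=0$ with zero boundary values, and put $T_If=W-\lambda_I(W)u$. Then (4.1) is clear. Write $W=\sum_JW_J$, where $W_J$ corresponds to $f1_J$. Introduce the seminorms
$$o_P(W)=\max_{P'\sim P}\Big(\big[\nabla(W-\lambda_P(W)u)\big]_{P'}+\big[(W-\lambda_P(W)u)/\delta\big]_{P'}\Big).$$
We claim that
$$o_P(W_J)\lesssim K_\kappa(P,J)[f]_J.\tag{4.3}$$

Put $r=r(P,J)$, and let $C_0$ be a large constant. If $r\le C_0\min\{\ell(P),\ell(J)\}$, then $K_\kappa(P,J)\asymp1$. In this case (4.3) follows from $\|\nabla W_J\|_2\lesssim\|f\|_{L^2(J)}$ and Poincaré's inequality on a ball of radius $\asymp\ell(P)$ containing $\hat P$ and centered on $\partial\Omega$. Note that $W_J$, extended by zero, vanishes on a fixed fraction of that ball.

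Otherwise, the set $\tilde P=\bigcup_{P'\sim P}2P'$ is at distance $\asymp r$ from $4J$. For $X\notin4J$ we have $W_J(X)=-\int_J\nabla_YG(X,Y)\cdot f(Y)\,dY$. Caccioppoli's and Harnack's inequalities give $|W_J(X)|\lesssim\omega_J[f]_J\,G(X,X_J)$. By Proposition 3.1(3),
$$\frac{|W_J|}u\lesssim H:=\Big(\frac{\ell(J)}r\Big)^\kappa\frac{\omega_J}{\omega_{P,J}}[f]_J$$
on $\tilde P$. When $\ell(P)$ is much smaller than $r$, the same bound holds on $\Omega\cap B(x_P,cr)$ for a small constant $c$, and $W_J$ is a solution there. We then apply Proposition 3.1(2). In all cases
$$|W_J/u-\lambda_P(W_J)|\lesssim(\ell(P)/r)^\kappa H=K_\kappa(P,J)[f]_J\quad\text{on }\tilde P.$$
Caccioppoli's inequality for the solution $W_J-\lambda_P(W_J)u$ now gives (4.3).

Summing over $J$ and using Cauchy–Schwarz, we get $o_P(W)^2\lesssim\sum_JK_\kappa(P,J)[f]_J^2$. Also $|\lambda_{P'}(W)-\lambda_P(W)|\lesssim o_P(W)$ for $P'\sim P$. By parts 2 and 1 of Lemma 3.1,
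$$\|T_If\|_{I,1}^2\lesssim\sum_PK(I,P)\big(o_P(W)^2+|\lambda_P(W)-\lambda_I(W)|^2\big)\lesssim\sum_PK(I,P)\,o_P(W)^2\lesssim\|f\|_I^2.$$
So $T_I$ extends to $\mathcal X$, and (4.1) persists.

If $Z\in\mathcal Y$ has compact support, then $T_I(A_0\nabla Z)=-Z+\lambda_I(Z)u$. Moreover $T_I(\Theta\nabla Z)=0$, since $\Theta\nabla Z$ is divergence free. By density both identities hold for $Z=u$, which is (4.2). $\square$

In view of (4.2), we measure a complex matrix function $E$ near $I$ by
$$\alpha_E(I)=\inf_{b,\Theta}\big\|(E-bA_0-\Theta)\nabla u\big\|_I.$$
Clearly $\alpha_E(I)\lesssim\|E\|_\infty$. Below, $\varepsilon_0>0$ is a small constant. It depends only on $n$, the NTA constant and the ellipticity bounds of $A_0$.

**Proposition 4.1.** *Let $\|E\|_\infty<\varepsilon_0$ and $A=A_0+E$. There are functions $U_I\in\mathcal Y$, depending holomorphically on $E$, with the following properties.*

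1. *$\operatorname{div}A\nabla U_I=0$, $\lambda_I(U_I)=1$, and any two of the $U_I$ are proportional.*
2. *$\|U_I-u\|_{I,1}\lesssim\alpha_E(I)$.*
3. *If $E$ is real symmetric, then $U_I$ is a positive multiple of $u_A$.*

*Proof.* The operator $S_IW=T_I(E\nabla W)$ on $\mathcal Y$ has norm at most $1/2$ with respect to $\|\cdot\|_{I,1}$. Put $U_I=(1-S_I)^{-1}u$. The equation and the normalization follow from (4.1). Also by (4.1), $(1-S_I)U_{I'}$ is a multiple of $u$, so $U_{I'}$ is a multiple of $U_I$. This proves (1). For any $b$ and $\Theta$, (4.2) gives
$$U_I-u=(1-S_I)^{-1}T_I\big((E-bA_0-\Theta)\nabla u\big),$$
which proves (2).

Let $E$ be real symmetric, so that $U_I$ is real. Put $m=\inf_{\hat I}u$. The subsolution $(m-U_I)_+$ is at most $|U_I-u|$ on $\hat I$. By (2) and local boundedness of subsolutions, it is $\lesssim\varepsilon_0m$ on $I$. Thus $0<U_I\lesssim u$ on $I$.

Fix $I_0$ and write $U_{I_0}=c_JU_J$, where $c_J\ne0$. We see that $U_{I_0}$ has no zeros, so it is positive. For $J'\sim J$, part 2 gives $c_{J'}/c_J=\lambda_{J'}(U_J)=1+O(\varepsilon_0)$. The chain from $I_0$ to $J$ used in Lemma 3.1 has $\lesssim\log\big(r(I_0,J)^2/\ell(I_0)\ell(J)\big)$ members. With Proposition 3.1(1), this shows that $U_{I_0}=O(\delta^{\kappa-C\varepsilon_0})$ on bounded sets. Hence $U_{I_0}$ vanishes continuously on $\partial\Omega$, and (3) follows from the uniqueness of $u_A$. $\square$

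We pass to the boundary by means of the flux
$$\langle f,\phi\rangle=-\int_\Omega f\cdot\nabla\phi\,dX.$$
Our *test functions* are the $\phi_{x,r}$ and the $\phi_Q$. For $\phi_Q$, put $r=\ell(Q)$ and take some $x\in Q$. A test function is *attached* to $I$ if $r\asymp\ell(I)$ and $|x-x_I|\lesssim\ell(I)$. We fix the constants here so large that each of the following groups is attached to a single Whitney cube:

- a pair of functions $\phi_{x,r},\phi_{x',r'}$ as in the definition of $\mathcal B$;
- the functions $\phi_Q$ for a cube and its children;
- the functions $\phi_Q$ for all cubes with $t\le\ell(Q)<2t$ that meet a given surface ball of radius $t$.

This is possible by the corkscrew condition.

**Lemma 4.2.** *If $\phi$ is attached to $I$, then $|\langle f,\phi\rangle|\lesssim\omega_I\|f\|_I$ and $\langle\Theta\nabla u,\phi\rangle=0$. If $A\in\mathcal M$ and $\nabla u_A\in\mathcal X$, then*
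$$\langle A\nabla u_A,\phi_Q\rangle=\omega_A(Q)=\omega_A(\overline Q).\tag{4.4}$$

*Proof.* Let $\phi$ be locally Lipschitz in $\Omega$ and supported in $B(x_I,C\ell(I))$. Put $s_J=\ell(J)\sup_J|\nabla\phi|$. Then $|\langle f,\phi\rangle|\le\sum_Js_J\omega_J[f]_J$, and Cauchy–Schwarz gives
$$|\langle f,\phi\rangle|^2\lesssim\|f\|_I^2\ \omega_I\sum_Js_J^2\Big(\frac{\ell(I)}{\ell(J)}\Big)^\theta\omega_J.\tag{4.5}$$
For $\phi_{x,r}$ we have $s_J\lesssim\ell(J)/\ell(I)$ and use (3.3). For $\phi_Q$ we have $s_J\lesssim1$ on $\mathcal S(Q)$ and $s_J=0$ elsewhere, and we use (3.2) and $\theta<\eta$. In both cases the sum is $\lesssim\omega_I$. Next, $\langle\Theta\nabla Z,\phi\rangle=0$ for compactly supported $Z\in\mathcal Y$, hence for $Z=u$ by density.

For small $s>0$, let $g_s$ be either of the functions
$$(1-\operatorname{dist}(\cdot,Q)/s)_+,\qquad\min\{1,\operatorname{dist}(\cdot,\partial\Omega\setminus Q)/s\}.$$
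Define $\phi^s$ by replacing the coefficient of $\psi_J$ in $\phi_Q$ with $g_s(x_J)$ whenever $\ell(J)\le s$. Then $\phi^s$ is Lipschitz with boundary values $g_s$, so $\langle A\nabla u_A,\phi^s\rangle=\int g_s\,d\omega_A$ by (2.1).

The difference $\phi^s-\phi_Q$ lives on cubes $J$ with $\ell(J)\lesssim s$ which lie within $Cs$ of both $Q$ and $\partial\Omega\setminus Q$. On these cubes $|\nabla\phi^s|\lesssim1/s$. By (3.1) and (3.2), the sum in (4.5) for this difference is $\lesssim(s/\ell(Q))^{\eta-\theta}\omega(Q)$. Letting $s\to0$ for the two choices of $g_s$ gives (4.4). $\square$

In particular $\langle A_0\nabla u,\phi\rangle\asymp\omega_I$ for every $\phi$ attached to $I$. Fix $I_0$, put $U=U_{I_0}$, and define
$$M_E(\phi)=\frac{\langle A\nabla U,\phi\rangle}{\langle A_0\nabla u,\phi\rangle},\qquad A=A_0+E.$$
For real symmetric $E$, this is a ratio of two elliptic measures. The next result shows that it keeps a logarithm when $E$ is complex.

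**Proposition 4.2.** *For each test function $\phi$ there is a holomorphic function $E\mapsto m_E(\phi)$ on the ball $\|E\|_\infty<\varepsilon_0$ with $e^{m_E(\phi)}=M_E(\phi)$ and $m_0(\phi)=0$. If $\phi$ and $\phi'$ are attached to $I$, then*
$$|m_E(\phi)-m_E(\phi')|\lesssim\alpha_E(I)\lesssim\|E\|_\infty.\tag{4.6}$$

*Proof.* Write $U=c_IU_I$ with $c_I\ne0$. Then $M_E=c_IN$, where $N$ is the same quotient formed with $U_I$. For any $b$ and $\Theta$, put $R=(E-bA_0-\Theta)\nabla u$. Then
$$A\nabla U_I=(1+b)A_0\nabla u+\Theta\nabla u+R+A\nabla(U_I-u).$$
By Lemma 4.2 and Proposition 4.1(2), every $\phi$ attached to $I$ satisfies
$$|N(\phi)-(1+b)|\lesssim\|R\|_I.$$
The choice $b=0$, $\Theta=0$ gives $|N(\phi)-1|\le1/8$. Taking the infimum over $b$ and $\Theta$ gives $|N(\phi)-N(\phi')|\lesssim\alpha_E(I)$.

Thus the holomorphic function $E\mapsto M_E(\phi)$ has no zeros on the ball, and it equals $1$ at $E=0$. It therefore has the required logarithm. The quotient $M_E(\phi)/M_E(\phi')=N(\phi)/N(\phi')$ stays in the disk $|z-1|<1/2$. By continuity, $m_E(\phi)-m_E(\phi')$ is its principal logarithm, and (4.6) follows. $\square$

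We shall use a standard consequence of Cauchy's estimates. A locally bounded map between complex Banach spaces is holomorphic if its compositions with a norming family of linear functionals are holomorphic on complex lines.

**Proof of Theorem 2.4.** By (4.6), $E\mapsto m_E(\phi_{x,r})$ is a bounded map from the ball $\|E\|_\infty<\varepsilon_0$ into $\mathcal B$. It is holomorphic by the criterion just stated. For real symmetric $E$, Proposition 4.1(3) and (2.1) show that it equals $\log\omega_{A_0+E}[x,r]-\log\omega[x,r]$ modulo constants. The function $\log\omega[x,r]$ lies in $\mathcal B$ because $\omega$ is doubling. Since $A_0\in\mathcal M$ was arbitrary, the theorem follows. $\square$

## 5 From the Bloch space to BMO, and proof of Theorem 2.3

Conservation of flux makes $M_E(\phi_Q)$ a martingale. We exploit this through a complex form of the dyadic criterion for $A_\infty$ in [FKP].

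**Proposition 5.1.** *Let $\mathcal Z$ be a complex Banach space of matrix functions, continuously embedded in $L^\infty$, such that $\|\alpha_E\|_{\mathcal C(\omega)}\le N\|E\|_{\mathcal Z}$. Then there is a holomorphic map $E\mapsto w_E$ from $\{E\in\mathcal Z:\|E\|_\infty<\varepsilon_0\}$ into $\mathrm{BMO}(\omega)$ with*
$$\|w_E\|_{\mathrm{BMO}(\omega)}\lesssim N\|E\|_{\mathcal Z}+N^2\|E\|_{\mathcal Z}^2.$$
*If $E$ is real symmetric, then $\omega_{A_0+E}$ is $A_\infty$-equivalent to $\omega$, and $w_E=\log(d\omega_{A_0+E}/d\omega)$.*

Note that $E$ is required to be small only in $L^\infty$.

*Proof.* Write $M(Q)=M_E(\phi_Q)$, $m(Q)=m_E(\phi_Q)$ and $a=\|\alpha_E\|_{\mathcal C(\omega)}$. Let $I_Q$ be a Whitney cube to which $Q$ and its children $Q'$ are attached. The function $\phi_Q-\sum\phi_{Q'}$ has compact support in $\Omega$, and $A\nabla U$ is divergence free. Hence
$$\omega(Q)M(Q)=\sum_{Q'}\omega(Q')M(Q').$$
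Thus the function
$$D_Q=\sum_{Q'}\Big(\frac{M(Q')}{M(Q)}-1\Big)1_{Q'}$$
has mean zero. The $D_Q$ are therefore mutually orthogonal in $L^2(\omega)$. By (4.6), $|D_Q|\lesssim\alpha_E(I_Q)$, and on $Q'$,
$$m(Q')-m(Q)=D_Q+O\big(\alpha_E(I_Q)^2\big).$$
Each Whitney cube occurs as $I_Q$ a bounded number of times, so
$$\sum_{Q\preceq Q_0}\alpha_E(I_Q)^2\omega(Q)\lesssim a^2\omega(Q_0).$$

Put $m_j=\sum_{Q\in\mathcal D_j}m(Q)1_Q$. On $Q_0$, the function $m_j-m(Q_0)$ is the sum of two terms. One is a martingale with $L^2$ norm $\lesssim a\,\omega(Q_0)^{1/2}$. The other is a partial sum of a series converging absolutely in $L^1$, with total norm $\lesssim a^2\omega(Q_0)$. Hence $m_j$ converges almost everywhere and in $L^1_{loc}(\omega)$ to a function $w_E$, and for all $j$ with $2^{-j}\le\ell(Q_0)$,
$$\frac1{\omega(Q_0)}\int_{Q_0}\big(|m_j-m(Q_0)|+|w_E-m(Q_0)|\big)\,d\omega\lesssim a+a^2.\tag{5.1}$$
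A surface ball is covered, up to a null set, by boundedly many cubes of comparable size. By (4.6), the values of $m$ on these cubes differ by $\lesssim a$. This proves the BMO bound.

Let $g$ be bounded with bounded support. The functions $E\mapsto\int m_jg\,d\omega$ are holomorphic, and by (5.1) they are locally bounded on each complex line, uniformly for large $j$. By Vitali's theorem their limit $\int w_Eg\,d\omega$ is holomorphic on lines. Such functionals, with $\int g\,d\omega=0$, contain a norming family for $\mathrm{BMO}(\omega)$. Hence $E\mapsto w_E$ is holomorphic.

Finally let $E$ be real symmetric, and normalize $u_A=U$. By (4.4), $M(Q)=\omega_A(Q)/\omega(Q)$, and $\omega_A$ does not charge the boundaries of the cubes. So $e^{w_E}=\lim e^{m_j}$ is the density of the absolutely continuous part of $\omega_A$. By (5.1) and Jensen's inequality, for every cube $Q$,
$$\omega_A(Q)\le C(a)\,\omega(Q)\exp(w_E)_Q\le C(a)\int_Qe^{w_E}\,d\omega.$$
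Every open set is a disjoint union of cubes, up to a set which is null for both measures. Hence $\omega_A$ has no singular part. The first inequality passes to surface balls, by doubling and the BMO bound. It is the criterion for $A_\infty$-equivalence recalled in section 2.1. $\square$

**Proof of Theorem 2.3.** Suppose $A_0\in\mathcal M$ and $\omega=\omega_{A_0}$ is $A_\infty$-equivalent to $\omega_*$. Taking $b=0$ and $\Theta=0$, we have
$$\alpha_E(I)^2\lesssim\sum_JK(I,J)E^*(J)^2.$$
By Lemmas 3.1(3) and 3.2(2), Proposition 5.1 applies at $A_0$ with $\mathcal Z=\mathcal F(\omega_*)$. It gives real-analyticity near $A_0$, with values in $\mathrm{BMO}(\omega)=\mathrm{BMO}(\omega_*)$.

It remains to check the assumption for $A_0=A_*+E$, where $E$ is any point of the set in the theorem. The matrices $A_*+tE$, $0\le t\le1$, have uniform ellipticity bounds, so one $\varepsilon_0$ serves for all of them. Divide the segment into finitely many steps of $L^\infty$ length less than $\varepsilon_0$. By Proposition 5.1, $A_\infty$-equivalence passes from each step to the next. $\square$

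## 6 Proof of Theorem 2.2

Now $\Omega$ is a chord-arc domain. Perturbations in $\mathcal O$ need not vanish at the boundary, and here the terms $bA_0$ and $\Theta$ become essential. To choose them, we need to know that the direction of $\nabla u$ varies slowly. Estimates of this kind are due to Azzam [Az] and David–Li–Mayboroda [DLM]. We include a short proof of the form we need.

**Lemma 6.1.** *Let $A_0=\mathrm{Id}$. There are real unit vectors $\nu_J$ and a function $\gamma$ on $\mathcal W$, with $\|\gamma\|_{\mathcal C(\sigma)}\lesssim1$, such that*
$$|\nu_J-\nu_{J'}|\lesssim\gamma(J)\quad(J'\sim J),\qquad[\nabla u-(\nabla u\cdot\nu_J)\nu_J]_J\lesssim\gamma(J).$$

*Proof.* We first show that
$$g(J)^2=\frac1{\omega_J}\int\psi_J\,\frac{\delta^2|\nabla^2u|^2}{u}\,dX$$
satisfies $\|g\|_{\mathcal C(\omega)}\lesssim1$.

Put $\rho(Q)=\omega(Q)/\sigma(Q)$, so that $u/\delta\asymp\rho(Q_J)$ on $\hat J$. Given $Q_0$, stop at the maximal descendants with $\rho(Q)/\rho(Q_0)\notin[1/L,L]$. The stopped cubes of low density have total $\omega$-measure at most $\omega(Q_0)/L$. Those of high density have total $\sigma$-measure at most $\sigma(Q_0)/L$. Since $\omega$ and $\sigma$ are $A_\infty$-equivalent, we can fix $L\lesssim1$ so that together they have $\omega$-measure at most $\omega(Q_0)/2$.

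Stop also, temporarily, at the size $2^{-j}$. This gives a finite disjoint family $\{Q_i\}$. The function $\chi=\phi_{Q_0}-\sum_i\phi_{Q_i}$ is the sum of the $\psi_J$ with $Q_J$ an unstopped descendant of $Q_0$. It has compact support, and on this support $u/\delta\asymp\rho(Q_0)$. Since $u$ is harmonic, the field
$$Z=u\,\nabla|\nabla u|^2-|\nabla u|^2\,\nabla u$$
satisfies $\operatorname{div}Z=2u|\nabla^2u|^2$ and $|Z|\lesssim(u/\delta)^3$. Integrating by parts and using (3.2), we get
$$\int\chi\,\frac{\delta^2|\nabla^2u|^2}u\lesssim\frac1{\rho(Q_0)^2}\int|Z||\nabla\chi|\lesssim\sum_{J\in\mathcal S(Q_0)}\omega_J+\sum_i\sum_{J\in\mathcal S(Q_i)}\omega_J\lesssim\omega(Q_0).$$
Let $j\to\infty$ and apply Lemma 3.2(1). This proves the bound for $g$.

By Proposition 3.1(1), there is $c\in(0,1/4)$ such that each ball $B_J=B(X_J,(1-c)\delta(X_J))$ contains a point where $u\le u(X_J)/2$. This ball also contains $\hat J$. Put
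$$\gamma(J)=\sup_{B_J}\delta^2|\nabla^2u|/u.$$
By the mean value property of $\nabla^2u$, $\gamma(J)^2$ is bounded by a multiple of the sum of $g(P)^2$ over boundedly many nearby cubes of comparable size. Hence $\|\gamma\|_{\mathcal C(\sigma)}\lesssim1$, by Lemma 3.2(2).

Let $\nu_J$ be the direction of $\nabla u(X_J)$, chosen arbitrarily if this vector is zero. On $B_J$ we have
$$|\nabla u-\nabla u(X_J)|\lesssim\gamma(J)u(X_J)/\ell(J),$$
which gives the second estimate. If $\gamma(J)$ is small, this inequality and the choice of $c$ force $|\nabla u(X_J)|\gtrsim u(X_J)/\ell(J)$, and the first estimate follows. If $\gamma(J)$ is not small, the first estimate is trivial. $\square$

Keep these $\nu_J$ and $\gamma$ fixed. For $A_0\in\mathcal M\cap\mathcal O$, with $u$, $\omega$ and $[\cdot]_J$ again referring to $A_0$, put
$$t_{A_0}(J)=[\nabla u-(\nabla u\cdot\nu_J)\nu_J]_J.$$
Call $A_0$ *regular* if $\omega$ is $A_\infty$-equivalent to $\sigma$ and $\|t_{A_0}\|_{\mathcal C(\sigma)}<\infty$. The identity is regular by [DJ] and Lemma 6.1.

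**Lemma 6.2.** *If $A_0$ is regular, then $\|\alpha_E\|_{\mathcal C(\omega)}\le C(A_0)\|E\|_{\mathcal O}$. For $A_0=\mathrm{Id}$, the constant depends only on $n$ and the chord-arc constants.*

*Proof.* Let $E_J$ and $A_J$ be the averages of $E$ and $A_0$ over $J$. Given $I$, put
$$b=\frac{E_I\nu_I\cdot\nu_I}{A_I\nu_I\cdot\nu_I},\qquad\tau=(E_I-bA_I)\nu_I,\qquad\Theta=\tau\nu_I^T-\nu_I\tau^T.$$
Since $\tau\cdot\nu_I=0$, the matrix $B=E_I-bA_I-\Theta$ annihilates $\nu_I$. Also $|b|+|B|\lesssim\|E\|_\infty$. On any cube $J$,
$$\begin{aligned}(E-bA_0-\Theta)\nabla u={}&(E-E_I)\nabla u-b(A_0-A_I)\nabla u\\&+B\big(\nabla u-(\nabla u\cdot\nu_J)\nu_J\big)+(\nabla u\cdot\nu_J)B(\nu_J-\nu_I).\end{aligned}$$
Its size $[\cdot]_J$ is therefore at most a constant times
$$\operatorname{osc}E(J)+|E_J-E_I|+\|E\|_\infty\big(\operatorname{osc}A_0(J)+|A_J-A_I|+t_{A_0}(J)+|\nu_J-\nu_I|\big).$$
Applying Lemma 3.1(2) to the three differences, we obtain
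$$\alpha_E(I)^2\lesssim\sum_JK(I,J)\Big(\operatorname{osc}E(J)^2+\|E\|_\infty^2\big(\operatorname{osc}A_0(J)^2+t_{A_0}(J)^2+\gamma(J)^2\big)\Big).$$
Lemmas 3.1(3) and 3.2(2) complete the proof. $\square$

**Proof of Theorem 2.2.** By Lemma 6.2, Proposition 5.1 applies at every regular $A_0$ with $\mathcal Z=\mathcal O$. So the map is real-analytic near each regular matrix. It remains to show that every matrix in $\mathcal M\cap\mathcal O$ is regular.

Let $A_0$ be regular, and let $A=A_0+E$ with $E\in\mathcal O$ real symmetric and $\|E\|_\infty<\varepsilon_0$. By Proposition 5.1, $\omega_A$ is $A_\infty$-equivalent to $\sigma$. By Proposition 4.1, $u_A=c_JU_J$, and Harnack's inequality gives $u_A\asymp c_Ju$ on $J$. Use Proposition 3.1(1) for both operators, together with $K(J,J)\asymp1$ and Proposition 4.1(2). With brackets referring to $A_0$, we get
$$t_A(J)\lesssim[\nabla U_J-(\nabla U_J\cdot\nu_J)\nu_J]_J\le t_{A_0}(J)+[\nabla(U_J-u)]_J\lesssim t_{A_0}(J)+\alpha_E(J).$$
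By Lemmas 6.2 and 3.2(2), $A$ is regular.

Any matrix in $\mathcal M\cap\mathcal O$ is joined to $\mathrm{Id}$ by a segment along which one $\varepsilon_0$ serves. Finitely many such steps show that it is regular. $\square$

## 7 Lipschitz deformations, and proof of Theorem 2.1

An arbitrary Lipschitz extension of $v$ need not have its gradient in $\mathcal O$. We construct one that does, depending linearly on $v$. The input is the following theorem of David and Semmes.

**Proposition 7.1** ([DS])**.** *Let $S\subset\mathbb R^N$ be an Ahlfors regular set of dimension $n$ with big pieces of Lipschitz graphs. Put*
$$\beta(x,t)^2=\inf_\Pi\ t^{-n-2}\int_{S\cap B(x,t)}\operatorname{dist}(y,\Pi)^2\,d\mathcal H^n(y),$$
*where $\Pi$ ranges over $n$-planes. Then $\beta(x,t)^2\,d\mathcal H^n(x)\,dt/t$ is a Carleson measure, with norm depending only on the constants in the hypotheses.*

Here "big pieces" means that a fixed fraction of each surface ball lies on a rotated Lipschitz graph with a fixed Lipschitz constant. By [DJ], the boundary of a chord-arc domain has this property. So does the graph of any Lipschitz function defined on that boundary, since one can lift the pieces.

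**Lemma 7.1.** *There is a linear extension operator $v\mapsto V$ from Lipschitz functions on $\partial\Omega$ to Lipschitz functions on $\mathbb R^{n+1}$, real on real functions and preserving constants, such that*
$$\operatorname{Lip}(V)+\|\operatorname{osc}\nabla V\|_{\mathcal C(\sigma)}\lesssim\|v\|.$$

*Proof.* In this proof we use the Whitney cubes, and the partition of unity, of the whole set $\mathbb R^{n+1}\setminus\partial\Omega$. Write $\operatorname{Var}_\Delta$ for the variance with respect to normalized surface measure on $\Delta$.

Let $\Delta$ be a surface ball of radius $t$, and let $N$ be a unit eigenvector for the smallest eigenvalue of the form $p\mapsto\operatorname{Var}_\Delta(p\cdot x)$. Then
$$\operatorname{Var}_\Delta(p\cdot x)\gtrsim t^2\,|p-(p\cdot N)N|^2.\tag{7.1}$$
Indeed, if two eigenvalues were much smaller than $t^2$, half of the mass of $\Delta$ would lie within $\epsilon t$ of an $(n-1)$-plane, with $\epsilon$ small. But Ahlfors regularity bounds the mass of such a neighborhood by $C\epsilon t^n$.

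Let $\Delta_J=\Delta(x_J,C_1\ell(J))$, with $C_1$ so large that $\Delta_{J'}\supset\Delta(x_J,\ell(J))$ whenever $J'\sim J$. Let $N_J$ be the corresponding eigenvector. Among affine functions with gradient orthogonal to $N_J$, let $a_J$ be the best $L^2(\Delta_J)$ approximation to $v$. It is linear in $v$. Put $V=\sum\psi_Ja_J$ off $\partial\Omega$, and $V=v$ on $\partial\Omega$.

For the estimates we may assume that $v$ is real and scalar with $\|v\|=1$. Put $\ell=\ell(J)$. Since $\operatorname{Var}_{\Delta_J}a_J\le\operatorname{Var}_{\Delta_J}v\lesssim\ell^2$, (7.1) gives $|\nabla a_J|\lesssim1$.

Let $\ell^2\beta_J^2$ be the sum of the two smallest eigenvalues of the form
$$q(p,s)=\operatorname{Var}_{\Delta_J}(p\cdot x+sv),\qquad(p,s)\in\mathbb R^{n+2}.$$
This is the least mean square distance from an $n$-plane of the graph of $v$ over $\Delta_J$. Thus $\beta_J\lesssim1$, and Proposition 7.1 gives $\|\beta_J\|_{\mathcal C(\sigma)}\lesssim1$.

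On the unit circle of some two-dimensional subspace we have $q\le\ell^2\beta_J^2$. This circle contains a vector with $s=0$. Hence
$$\operatorname{Var}_{\Delta_J}(N_J\cdot x)\le\ell^2\beta_J^2.\tag{7.2}$$
The circle also contains a vector $(p,s)$ with $p\perp N_J$. For this vector, (7.1) gives $|p|\lesssim\beta_J+|s|$. So $|s|\gtrsim1$ when $\beta_J$ is small, and then
$$\frac1{\sigma(\Delta_J)}\int_{\Delta_J}|v-a_J|^2\,d\sigma\le\operatorname{Var}_{\Delta_J}(v+p\cdot x/s)\lesssim\ell^2\beta_J^2.\tag{7.3}$$
When $\beta_J$ is not small, the bound between the two ends of (7.3) is trivial.

Now let $J'\sim J$ and $\beta=\beta_J+\beta_{J'}$. Apply (7.1) on $\Delta(x_J,\ell)$, with its eigenvector $N$. By (7.2), both $N_J$ and $N_{J'}$ equal $\pm N+O(\beta)$. Hence $\nabla a_J\cdot N$ and $\nabla a_{J'}\cdot N$ are $O(\beta)$. By (7.3), the part of $\nabla(a_J-a_{J'})$ orthogonal to $N$ is $O(\beta)$, and $|a_J-a_{J'}|\lesssim\beta\ell$ at some point of $\Delta(x_J,\ell)$. Consequently
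$$|a_J-a_{J'}|+\ell\,|\nabla(a_J-a_{J'})|\lesssim\beta\ell\quad\text{on }J.$$
Since $V-a_J=\sum_{J'\sim J}\psi_{J'}(a_{J'}-a_J)$ on $J$, we have there
$$|\nabla V-\nabla a_J|\lesssim\sum_{J'\sim J}\beta_{J'}.$$
This proves $|\nabla V|\lesssim1$ and the Carleson bound. Finally $|V-v(x_J)|\lesssim\ell(J)$ on $J$, so $V$ is Lipschitz across $\partial\Omega$. $\square$

**Proof of Theorem 2.1.** Apply Lemma 7.1 to each component of $v$. Then $v\mapsto DV$ is a bounded linear map into $\mathcal O$. The space $\mathcal O$ is a Banach algebra, because
$$\operatorname{osc}(E_1E_2)\le\|E_1\|_\infty\operatorname{osc}E_2+\|E_2\|_\infty\operatorname{osc}E_1.$$
By the Neumann series, the map
$$E(v)=\det(\mathrm{Id}+DV)\,(\mathrm{Id}+DV)^{-1}(\mathrm{Id}+DV^T)^{-1}-\mathrm{Id}$$
is holomorphic from a ball $\|v\|<\varepsilon$ into $\mathcal O$, with $\|E(v)\|_{\mathcal O}\lesssim\|v\|$. We take $\varepsilon$ so small that $\|E(v)\|_\infty<\varepsilon_0$ and $\operatorname{Lip}(V)<1$.

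By Lemma 6.2 and Proposition 5.1 with $A_0=\mathrm{Id}$, the map $v\mapsto w_{E(v)}$ is holomorphic and bounded, with values in $\mathrm{BMO}(\sigma)$. Cauchy's estimates give the asserted expansion for it.

For real $v$, the matrix $\mathrm{Id}+E(v)$ is the matrix $A_\Phi$ of (2.2), with $\Phi=\mathrm{id}+V$. The positive harmonic function of $\Omega_v$, composed with $\Phi$, is $u_{A_\Phi}$. A change of variables in (2.1) shows that $\omega_{A_\Phi}$ is the pull-back of the harmonic measure of $\Omega_v$. Hence
$$\log k_v=\log k_0+w_{E(v)},$$
and the theorem is proved. $\square$

**Proof of Corollaries 2.1 and 2.2.** The domain above the graph of $\varphi$ is chord-arc. Replacing $\varphi$ by $\varphi+\psi$ corresponds to the deformation $v(x,\varphi(x))=(0,\psi(x))$. This is linear in $\psi$, with $\|v\|\le\|\nabla\psi\|_\infty$, and
$$k_{\varphi+\psi}(x)=k_v(x,\varphi(x))\sqrt{1+|\nabla\varphi(x)|^2}.$$
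The last factor does not depend on $\psi$, and the projection identifies $\mathrm{BMO}(\sigma)$ with $\mathrm{BMO}(\mathbb R^n)$. So Corollary 2.1 follows from Theorem 2.1. For Corollary 2.2, apply Theorem 2.1 to both domains and subtract. $\square$
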